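\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\PP}{\mathcal P}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\head}[1]{\vskip 8pt\noindent{\bf #1}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\Box$\vskip 8pt}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\sl Classification of spin TQFT's\\[0.3cm] by braided fusion categories}
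\vskip 24pt
\parbox{11cm}{\small{\bf Abstract}: We classify the 3-dimensional spin TQFT's,
with values in super vector spaces, which assign a line to the sphere.
No extension to circles, unitarity or spin-statistics relation is assumed.
Each braided fusion category whose transparent objects form the category of
super vector spaces yields 96 such theories, and every theory occurs exactly
once. The category need not be ribbon. We deduce that Blanchet's formula for
the spin type and cohomological refinements holds in every simple TQFT
with these structures.}
\end{center}
\vskip 16pt

{\Large\sl Introduction}
\vskip 12pt

A modular category determines a topological quantum field theory (TQFT)
\cite{T}. In the presence of suitable invertible objects, this theory can be
refined by spin structures or cohomology classes. The first spin TQFT's of
this kind were obtained from the Kauffman bracket in \cite{BM,B1}. Blanchet
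\cite{Bl} found refined invariants in Homfly skein theory, and Beliakova
\cite{B2} built the corresponding TQFT's. More general modular categories are
treated in \cite{BBC,GR}. Sawin \cite{S} obtained invariants of closed spin
3-manifolds from certain non-modular categories, and also from Hopf algebras
without a ribbon element.

All these constructions lead from algebra to topology. The problem of finding
all TQFT's, and their spin analogues, is raised in \cite[Section 8]{O}.
Oriented theories which extend to circles are classified by modular categories
\cite{BDSV,L}. In that setting the category is part of the data, being the
value of the circle. A TQFT in Atiyah's sense has no such value. Juh\'asz
\cite{Ju} described the oriented ones by algebras which contain the mapping
class group representations of all genera.

\vskip 8pt
In this article we classify spin TQFT's in Atiyah's sense, under the sole
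hypothesis that they are {\it simple}, i.e. that the sphere has a
one-dimensional space. We show (Theorem \ref{main}) that their isomorphism
classes are in bijection with the equivalence classes of triples
$(\B,\eta,\kappa)$. Here $\B$ is a braided fusion category whose transparent
objects form the category of super vector spaces, and
$$\eta^2=2/\dim\B,\qquad \kappa^{48}=\xi(\B),$$
where $\xi(\B)\neq0$ is the value of a surgery link of the $K3$ surface.
Neither a ribbon structure nor a modular extension of $\B$ is required.
On fusion categories without pivotal structure, see \cite{FC}.

The main task is to produce a category from a theory which knows only closed
surfaces. We first prove that the algebra of the torus is semisimple. Its
idempotents serve as colors for links, and we show that the resulting category
of tangles has at most exponential growth. Deligne's theorem then allows us to
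remove almost all of its transparent objects. What remains is a fusion category.

In the last section we apply this to the spin$^d$ structures and cohomology
classes of \cite{Bl,B2}. In any simple TQFT with these structures, the
invariant of a closed manifold is, up to normalization, an evaluation
$\br{L(\omega_{h_1},\dots,\omega_{h_m})}$ of a surgery link in a graded ribbon
fusion category.

\section{Definitions}

\noindent{\bf Spin cobordisms.}
Manifolds are compact and smooth. As in \cite{BM}, those of dimension at most 3
carry an orientation, a spin structure and a $p_1$-structure. We regard these
as structures on the stable tangent bundle. The $p_1$-structure accounts for
the anomaly \cite{BHMV}. On curves and surfaces it is unique up to isomorphism.
On a closed connected 3-manifold it is classified by the integer
$\sigma(M)=3\sign W-p_1(W,M)$, where $\partial W=M$. We give $S^3$ the structure
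with $\sigma=0$. The deck transformation of the spin structure is called the
{\it flip}.

Put $S=\partial D^2$. A framed oriented knot $K\subset M$ inherits a structure,
and its tubular neighborhood is $K\times D^2$. We call $K$ {\it even} if its
spin structure bounds, and {\it odd} otherwise. In $S^3$ this is the parity of
the framing. The structure extends over the trace of a surgery on an even link
$L$, and $\sigma(S^3(L))=3\sign L$. Up to a change of the $p_1$-structure, any
two connected 3-manifolds with the same boundary are related by surgery on an
even link, because $\Omega_3^{Spin}=0$.

\head{Spin TQFT's.}
A spin TQFT $(V,Z)$ is a symmetric monoidal functor from the category of closed
surfaces and 3-cobordisms to that of finite-dimensional complex super vector
spaces and even maps. A vector in $V(\Sigma)$ is {\it neutral} if it is even
and fixed by the flip. The vector of a 3-manifold is neutral.

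Assume that $\dim V(S^2)=1$. Then the ball spans $V(S^2)$, and
$\eta=Z(S^3)\neq0$. An {\it index one surgery}, which replaces two balls by
$S^2\times I$, divides $Z$ by $\eta$. In particular $Z(S^2\times S^1)=1$ for
$\sigma=0$. Raising the $p_1$-structure by one is a connected sum with a
sphere, so it multiplies $Z$ by a constant $\kappa\neq0$.

By $H$ we denote a handlebody in $\mathbb R^3$. If a surface $\Sigma$ bounds,
the connected sum of its components has Arf invariant zero, so it is
isomorphic to some $\partial H$. The cobordism $\Sigma\to\partial H$ made of
1-handles, followed by its reverse, differs from $\Sigma\times I$ by index one
surgeries. We shall say that $\Sigma$ is a {\it retract} of $\partial H$.

\head{Ribbon categories.}
Our categories are $\mathbb C$-linear with $\End(1)=\mathbb C$. Direct sums and
images of idempotents are added without mention. We write $\br Y$ for the
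dimension, $\theta_Y$ for the twist and $\br\Gamma$ for the value of a closed
ribbon graph. A morphism $f$ is {\it negligible} if $\tr(fg)=0$ for all $g$.
A functor is {\it dominant} if every object of its target is a summand of an
image. A category is {\it moderate} if, for any finite set of objects,
$\dim\Hom(1,W)$ grows at most exponentially with the length of a tensor word
$W$ in these objects.

The following is a special case of a result of Etingof and Penneys \cite{EP}.

\begin{lem}\label{ss}
A moderate ribbon category without non-zero negligible morphisms is semisimple.
\end{lem}

\pf It suffices to show that each algebra $\End(X)$ has zero radical. Otherwise
the last non-zero power of the radical contains an $f$ with $f^2=0$ and
$\tr f\neq0$. Lift each permutation $s$ of $k$ letters to a braid $\beta_s$. Then
$\tr(\beta_s^{-1}\beta_t f^{\otimes k})=\delta_{st}(\tr f)^k$, since for
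$s\neq t$ two copies of $f$ lie on one component of the closure. Hence
$\dim\End(X^{\otimes k})\geq k!$, a contradiction. \qed

\noindent{\bf Deligne's theorem.} {\it A semisimple moderate rigid symmetric
category has a super fibre functor, i.e. a linear symmetric monoidal functor to
super vector spaces, and this functor is unique up to isomorphism.} See
\cite{D}, and \cite[Section 6]{C} for categories which are not finitely generated.

\subsection{$\PP$-modular categories}

An object is {\it transparent} if its double braiding with every object is
trivial. Let $\PP$ be the symmetric ribbon category of super vector spaces with
an even involution, this involution being the twist. It has four simple objects
$p$. They are invertible, and $(\br p,\theta_p)$ takes the four values
$(\pm1,\pm1)$.

\begin{dfn}
A ribbon fusion category is $\PP$-modular if its transparent objects form
$\PP$. A braided fusion category is slightly degenerate if its transparent
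objects form the category of super vector spaces.
\end{dfn}

Let $W_\PP$ denote the largest transparent summand of $W$. Comparing dimensions
and twists, we see that $Y\otimes p\not\cong Y$ for simple $Y$ and $p\neq1$.
Therefore
\begin{equation}\label{free}
(Y\otimes Y^*)_\PP=1.
\end{equation}
On an even knot, the color $Y\otimes p$ is equivalent to $\br pY$. On an odd knot
it is equivalent to $\br p\theta_pY$.

\begin{lem}\label{bij}
Up to equivalence, $\PP$-modular categories $\R$ correspond bijectively to
slightly degenerate categories $\B$. The rank and the dimension of $\R$ are
twice those of $\B$.
\end{lem}

\pf The even line with twist $-1$ generates a braided subcategory
${\rm Rep}(\Z_2)$ of $\R$. Let $\B$ be the de-equivariantization of the braided
category $\R$ by it \cite[8.23]{EGNO}. By (\ref{free}), the functor $\R\to\B$
sends simple objects to simple objects and is two-to-one on them. Hence $\B$ is
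slightly degenerate.

Conversely, $\B$ has a canonical tensor isomorphism $g:X\to X^{****}$. The pairs
$(X,j)$ with $j:X\to X^{**}$ and $j^{**}j=g$ form a spherical fusion category
$\tilde\B$, which is a $\Z_2$-equivariantization of $\B$ \cite[7.21]{EGNO}.
It inherits the braiding, so it is ribbon. Over a simple $X$ lie two simple
objects $(X,\pm j)$, of opposite dimension and twist. Thus $\tilde\B$ is
$\PP$-modular, and it gives back $\B$.

These $\pm j$ are the only isomorphisms $X\to X^{**}$ with equal left and right
traces. Therefore, if $\B$ comes from $\R$, the pivotal structure of $\R$
defines a ribbon functor $\R\to\tilde\B$. It is bijective on simple objects,
hence an equivalence. \qed

We also need a variant of the modularization of Brugui\`eres and M\"uger
\cite{Br,Mu}. Let $\T$ be a semisimple moderate ribbon category and $\E$ its
subcategory of transparent objects. Assume that $\E$ contains invertible
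objects with all four values of $(\br p,\theta_p)$. On $\E$ the twist is a
tensor involution. So a super fibre functor on $\E$ is the same as a ribbon
functor $\Phi:\E\to\PP$, and Deligne's theorem provides a unique one.

Let $O$ be the ind-object of $\E$ with $\Hom(U,O)=\Hom(\Phi U,1)$. It is a
transparent commutative algebra with trivial twist. The free $O$-modules
therefore form a ribbon category $\R(\T)$, with a dominant ribbon functor
$G:\T\to\R(\T)$ and $\Hom(GX,GY)=\Hom(X,Y\otimes O)$. If $W_\E$ is the largest
transparent summand of $W$, then
\begin{equation}\label{hom}
\Hom(GW,1)=\Hom(\Phi W_\E,1).
\end{equation}
It follows that $\R(\T)$ has finite-dimensional morphism spaces and no non-zero
negligible morphisms. It contains $\PP$ as a full subcategory, and $G|_\E=\Phi$.

\begin{lem}\label{univ}
Let $G':\T\to\R'$ be a dominant ribbon functor to a $\PP$-modular category, with
$G'(W_\E)=(G'W)_\PP$ for all $W$. Then $\R'\simeq\R(\T)$.
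\end{lem}

\pf We may take $\Phi=G'|_\E$. The counit $\Phi(O)\to1$ is an algebra map, so
$G'$ factors through $\R(\T)$. By (\ref{hom}) and duality the induced functor is
fully faithful. It is also dominant. \qed

\section{Spin TQFT's from $\PP$-modular categories}

Let $\R$ be $\PP$-modular. Choose $\eta$ with $\eta^2=4/\dim\R$ and set
\begin{equation}\label{kirby}
\omega=\frac\eta4\sum_{Y\ {\rm simple}}\br Y\,Y .
\end{equation}

\noindent{\bf Killing property.} A $0$-framed $\omega$-colored ring around $W$
acts as $\eta^{-1}$ times the projection onto $W_\PP$ (see \cite{Br,Mu}). Hence
the $0$-framed unknot and Hopf link, colored by $\omega$, have the values
$\eta^{-1}$ and $1$.

\head{The invariant.}
Let $L$ be an even link and $\Gamma\subset S^3(L)$ an $\R$-colored ribbon graph.
We use two known facts. First, $\br{L(\omega)\cup\Gamma}$ depends only on the
4-manifold defined by $L$ and on the graph in its boundary. It is their
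Crane--Yetter--Kauffman invariant, up to normalization (see \cite{CGHP}).
Second, if two even links have equal signatures, any spin diffeomorphism of
the surgered manifolds extends to the 4-manifolds after adding $0$-framed Hopf
links \cite[proof of Theorem 1]{S}. So $\br{L(\omega)\cup\Gamma}$ depends only
on the spin manifold $S^3(L)$, on $\Gamma$ and on $\sign L$.

Let $L_0$ be an even link of signature 16 which presents the sphere, e.g. the
mirror image of the $K3$ link. Put $\xi=\br{L_0(\omega)}$. This number is
non-zero, since the split union of $L_0$ and its mirror image has the value 1.
It is independent of the sign of $\eta$, since $L_0$ has an even number of
components. Choose $\kappa$ with $\kappa^{48}=\xi$. By Rokhlin's theorem,
\begin{equation}\label{tau}
\tau(M,\Gamma)=\eta\,\kappa^{\sigma(M)-3\sign L}\,\br{L(\omega)\cup\Gamma}
\end{equation}
is independent of the even link $L$ presenting the spin manifold $M$
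(compare \cite{S}). We extend $\tau$ multiplicatively to disjoint unions.
Surgery on an even knot has the same effect as coloring it by $\omega$. An index
one surgery divides $\tau$ by $\eta$, because it forms a connected sum or adds a
$0$-framed unknot to $L$.

Let $\U_\R$ be the linear category of closed surfaces and cobordisms containing
closed $\R$-colored graphs, modulo the morphisms which are negligible for
$\tau$. This is the universal construction of \cite{BHMV}. By itself it gives no
vectors for a non-bounding surface. We obtain them from Deligne's theorem, which
is used in a similar way in \cite{KOK,Me}.

\begin{thm}\label{exist}
The category $\U_\R$ has a super fibre functor, unique up to isomorphism. It
restricts to a simple spin TQFT $Z_{\R,\eta,\kappa}$ with closed invariants
(\ref{tau}).
\end{thm}

\pf If $\Sigma$ does not bound, then $\Hom(\emptyset,\Sigma)=0$. Otherwise
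$\Sigma$ is a retract of some $\partial H$ of the same total genus $g$.
Replacing surgeries by $\omega$, we see that $\Hom(\emptyset,\partial H)$ is
spanned by graphs in $H$. Its dimension is thus at most that of
$\Hom(1,(\bigoplus_Y Y\otimes Y^*)^{\otimes g})$. So $\U_\R$ is moderate, and
Lemma \ref{ss} and Deligne's theorem apply. By the rule for index one surgeries,
the ball is an isomorphism $\emptyset\to S^2$. \qed

\noindent{\bf Example.} Take the reduced $SU(N,K)$ category of \cite{Bl,B2} in the
spin case, with $\gcd(N,K)=2$. Its part of degree zero has two simple
transparent objects, with twists $\pm1$. Its product with the category of
super vector spaces (with trivial twist) is $\PP$-modular. For suitable
$\eta,\kappa$ and $\sigma(M)=0$, formula (\ref{tau}) gives $\eta$ times
Blanchet's spin invariant.

\section{The algebra of the torus}

From now on $(V,Z)$ is an arbitrary simple spin TQFT. Then $F\mapsto Z(F\times S)$
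is a 2-dimensional spin TQFT. Let $S_0=S$ and $S_1$ be the even and the odd
circle, and put $A_j=V(S_j\times S)$. The space $A=A_0$ is a supercommutative
Frobenius algebra. Its unit and its even trace $\varepsilon$ are given by
$D^2\times S$.

The flip acts trivially on $A_j$. Indeed, a full rotation of $S$ is a spin
isotopy from the identity to the flip, so the flip acts by a power of $\kappa$.
But it fixes the vector of $S_j\times D^2$, which is non-zero because this solid
torus embeds in $S^3$.

If a 3-manifold contains $F\times S$, we can {\it insert} $x\in A$ on $F$, by
removing $(\text{disc})\times S$ and putting $x$ on the new boundary. In
particular, a curve $\gamma\subset\Sigma$ with collar $I\times S$ gives an action
$x\mapsto x(\gamma)$ of $A$ on $V(\Sigma)$. Even elements acting along disjoint
curves commute with each other and with the flip.

\begin{thm}\label{torus}
The algebra $A$ is semisimple. In particular, it is purely even.
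\end{thm}

\pf The cobordisms $S\times F$ define a second supercommutative Frobenius algebra
$(A',\cdot\,,\varepsilon')$ on the same space. It is a product of local algebras,
called blocks.

Filling the outgoing boundary of $S\times(\text{pair of pants})$ with
$D^2\times S$ kills the fibre and yields a connected sum of two copies of
$D^2\times S$. Hence $\varepsilon$ is a non-zero multiple of a character
$\varphi$ of $A'$. The element $z$ defined by $\varepsilon'(z\cdot x)=\varphi(x)$
satisfies $x\cdot z=\varphi(x)z$. It is a non-zero multiple of the vector of
$D^2\times S$, so $\varphi(z)$ is a non-zero multiple of $Z(S^2\times S^1)$.
Thus $\varphi$ is the character of a one-dimensional block, spanned by $z$.

Let $q\in A'$ be the vector of $S\times(\text{punctured torus})$, so that
$\varepsilon'(q\cdot x)$ is the supertrace of the multiplication by $x$. On a
one-dimensional block $b$ with unit $1_b$ we have $\varepsilon'(q\cdot1_b)=1$,
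so $q$ acts there by a scalar $q_b\neq0$. The radical annihilates $q$. On every
other block, $q$ therefore lies in the radical and has square zero.

Suppose that $A$ has a non-zero radical. Its last non-zero power contains an
even $x$ with $x^2=0$ in $A$ and $\varepsilon(x)\neq0$. Insert $x$ on the annulus
in $(S\times I)\times S=S\times(I\times S)$, and regard the result as a vector
$y\in A'\otimes A'$. For $k\geq1$ the number
$$(\varepsilon'\otimes\varepsilon')\bigl(y^k\cdot(q^i\otimes q^j)\bigr)$$
is the invariant of a product $S\times\Sigma$, with $x$ inserted along $k$
disjoint curves $\gamma_1,\dots,\gamma_k$ of the closed surface $\Sigma$. It is
a multiple of the supertrace of $x(\gamma_1)\cdots x(\gamma_k)$, possibly
composed with the flip. This operator is nilpotent, so the number vanishes. For
$i,j\geq2$ we obtain
$$\sum_{b,b'}y_{bb'}^{\,k}\;q_b^{\,i-1}q_{b'}^{\,j-1}=0,$$
where $b,b'$ run over the one-dimensional blocks and $y_{bb'}$ is the
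coefficient of $1_b\otimes1_{b'}$. Some polynomial without constant term equals
1 at all $q_b$. Hence $\sum y_{bb'}^{\,k}=0$ for all $k\geq1$, and all $y_{bb'}$
vanish. But one of them is $(\varphi\otimes\varphi)(y)$, which is a non-zero
multiple of $\varepsilon(x)$. This is a contradiction. \qed

\begin{lem}\label{block}
Let $e\in A$ be a primitive idempotent and $a^2=\varepsilon(e)$. There are
neutral vectors $c_j\in eA_j$, with $c_0=a^{-1}e$ and $c_1$ unique up to sign,
such that for every 2-cobordism $F$ with $e$ inserted on each component
$$Z(F\times S)\Bigl(\bigotimes c\Bigr)=a^{\chi(F)}\bigotimes c .$$
Here each boundary circle carries $c_0$ or $c_1$ according to its parity.
\end{lem}

\pf A Dehn twist along $S$ is an even isomorphism $A_0\to A_1$. It commutes with
the action of $A$, which can be taken along a disjoint parallel curve. So both
$eA_j$ are even lines with trivial flip. Multiply the theory with $e$ inserted
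by $a^{-\chi(F)}$. The sphere and all tori then have the value 1, and by
connected sums so has every closed surface.

The disc now gives $c_0$. Choose $c_1$ so that the annulus with two odd
outgoing circles gives $c_1\otimes c_1$. A surface has an even number of odd
boundary circles. Its vector equals that of a union of discs and such annuli,
because both vectors lie in the same line and give 1 when capped off by the
same surface. This proves the claim if all circles are outgoing. The annuli
pair $c_j\otimes c_j$ to 1, so the general case follows by duality. \qed

Let $e_i$, $i\in\Lambda$, be the primitive idempotents of $A$. For each of them
we fix $a_i$ and $c^i_0,c^i_1$ as in the lemma.

\begin{lem}\label{growth}
The dimension of $V(\partial H)$ grows at most exponentially with the genus $g$.
\end{lem}

\pf Let $g\geq2$ and cut $\Sigma=\partial H$ into pairs of pants along $3g-3$
meridians. The idempotents along these curves split $V(\Sigma)$ into at most
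$|\Lambda|^{3g-3}$ summands. Let $U$ be one of them. For each meridian, attach
$(\text{band})\times S$ to its two collars in $\Sigma\amalg-\Sigma$. This is a
cobordism to the union of the $2g-2$ doubles of the pairs of pants.

Its composition with the reverse cobordism arises from the identity cobordism
by replacing, for each meridian, $(\text{two squares})\times S$ by
$(\text{annulus})\times S$. On $U\otimes U^*$ both squares carry the same
idempotent. By Lemma \ref{block} the composition acts there as a non-zero scalar.
Hence $(\dim U)^2\leq D^{2g-2}$, where $D$ is the largest dimension occurring in
genus two. \qed

\section{The category of a spin TQFT}

\noindent{\bf Decorations.}
The {\it colors} are the elements of $\Lambda$ and the simple objects of $\PP$.
A {\it cavity} is an embedded handlebody $Q$ with a neutral vector in
$V(\partial Q)$. An isotopy transports this vector unambiguously, since it is
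fixed by the flip and $H^2(Q;\Z)=0$. A {\it decoration} of a cobordism consists
of a colored framed oriented link and finitely many cavities, all disjoint.

We extend $Z$ to decorated cobordisms as follows. Each cavity is replaced by its
vector. The neighborhood $K\times D^2$ of an $i$-colored knot is replaced by
$c^i_0$ or $c^i_1$. A $p$-colored knot is erased and contributes the factor
$\br p$ if it is even, and $\br p\theta_p$ if it is odd.

Decorated tangles in $\mathbb R^2\times I$ form a ribbon category. The evaluation
$\br\Gamma=\eta^{-1}Z(S^3,\Gamma)$ of closed ones is multiplicative under split
union. Let $\T$ be the linear span of this category modulo the morphisms which
are negligible for this evaluation. We write $X_i$ for the point of color $i$.
The points of color $p$ are invertible and transparent in $\T$.

\begin{lem}\label{tangle}
The category $\T$ is moderate, and hence semisimple.
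\end{lem}

\pf Let $W$ be a word in the colors and their duals. We may assume that it is
{\it balanced}, i.e. that each color occurs as often as its dual, for otherwise
$\Hom(1,W)=0$. View tangles $t:1\to W$ and $t':W\to1$ as lying in complementary
balls of $S^3$. In each ball, close the $\PP$-colored strands by fixed arcs.
They are evaluated in one-dimensional morphism spaces of $\PP$, so this
multiplies $\br{t'\circ t}$ by a non-zero constant.

Pair off the remaining $2n$ endpoints by abstract arcs $m$, respecting colors
and orientations. Attach the 1-handles $m\times D^2$ to the first ball. We get a
handlebody $H$ of genus $n$ decorated by $t\cup m$, hence a vector
$z(t)\in V(\partial H)$. In the same way we get $z(t')\in V(-\partial H)$.

Glue the exteriors of these two decorations along $\partial H$. The result is
the exterior of $t'\circ t$ in $S^3$ with $F\times S$ attached. Here $F$ is the
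cobordism with $n$ saddles from $(t\cup m)\amalg(t'\cup m)$ to $t'\circ t$.
By Lemma \ref{block}, each $i$-colored saddle contributes $a_i^{-1}$. Thus
\begin{equation}\label{pair}
\br{t'\circ t}=C_W\,\bigl(z(t'),z(t)\bigr)
\end{equation}
with $C_W\neq0$ independent of $t$ and $t'$. So
$\dim\Hom(1,W)\leq\dim V(\partial H)$. Now apply Lemmas \ref{growth} and \ref{ss}.
\qed

\noindent{\bf Surgery.}
Surgery on an even knot replaces $S\times D^2$ by $D^2\times S$, whose vector is
the unit $\sum e_i=\sum a_ic^i_0$. With $\Omega=\sum a_iX_i$ we therefore have
\begin{equation}\label{surg}
Z(S^3(L),\Gamma)=\eta\,\br{L(\Omega)\cup\Gamma}
\end{equation}
for every even link $L$. Hence the $0$-framed unknot and Hopf link, colored by
$\Omega$, have the values $\eta^{-1}$ and $1$. Moreover, in $\T$ any strand can be
slid over an even $\Omega$-colored knot, since this is an isotopy after surgery.

Let $\pi_W\in\End(W)$ be $\eta$ times the $0$-framed $\Omega$-colored ring around
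$W$. It is the identity if $W$ is transparent. If $W$ is simple and
$\pi_W\neq0$, then sliding strands over the ring shows that $W$ is transparent.
So $\pi_W$ is the projection onto $W_\E$. Finally,
\begin{equation}\label{hopf}
\sum_i a_i\,\tr_{X_i}(\pi_{W\otimes X_i})=\eta\;\id_W ,
\end{equation}
where $\tr_{X_i}$ is the partial trace. Indeed, on the left $W$ passes through
one component of an $\Omega$-colored Hopf link. It is released by sliding over
the other one.

\begin{thm}\label{cat}
The category $\R=\R(\T)$ is $\PP$-modular, and each of its simple objects is a
summand of some $X_i\otimes p$. On even knots $\Omega$ is equivalent to
(\ref{kirby}). Furthermore, $\eta^2=4/\dim\R$ and $\kappa^{48}=\xi$.
\end{thm}

\pf In $\R$ the morphisms $\pi$ are still natural, being defined by the braiding.
They project onto objects of $\PP$, and they are the identity on transparent
objects. Hence the transparent objects of $\R$ are those of $\PP$.
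For $f\in\End(Y)$, equation (\ref{hopf}) gives
$$\eta\tr f=\sum_i a_i\tr\bigl(\pi_{Y\otimes X_i}\circ(f\otimes\id)\bigr).$$
If $f$ is nilpotent, each term on the right is the trace of a nilpotent
endomorphism in $\PP$, so $\tr f=0$. The radical of $\End(Y)$ is thus negligible,
and hence zero. So $\R$ is semisimple.

Now let $Y$ be simple and $f=\id$. Write $\mu(Y)$ for the coefficient of $Y$ in
the decomposition of $\Omega$ into simple objects. We get
$$\sum_p\br p\,\mu(Y^*\otimes p)=\eta\br Y\neq0 .$$
Hence every simple object is a summand of some $X_i\otimes p$, and there are only
finitely many of them. The same equation says that $\Omega$ and $\omega$ agree
on even knots, separately on each $\PP$-orbit of simple objects. Applying
(\ref{surg}) to the unknot and to $L_0$ gives the last two claims. \qed

\section{The classification}

\begin{thm}\label{iso}
The spin TQFT $Z$ is isomorphic to $Z_{\R,\eta,\kappa}$.
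\end{thm}

\pf A $\T$-{\it graph} is a decoration together with disjoint coupons containing
all its cavities. The functor $G$ turns it into an $\R$-colored graph. By
(\ref{surg}) and Theorem \ref{cat}, $Z(M,\Gamma)=\tau(M,G\Gamma)$ for closed $M$.
Let $\U_\T$ be the linear category of cobordisms with $\T$-graphs, modulo the
kernel of $Z$.

We first show that every neutral vector $v$ of a bounding surface comes from
$\U_\T$. Passing to a retract, we may take the surface to be $\partial H$, where
$H=B^3\cup(m\times D^2)$. We may also assume that $v$ is fixed by one primitive
idempotent along the meridian $\gamma$ of each handle. Close the arcs $m$ by
unknotted arcs $t\subset B^3$ to an even link, colored by these idempotents.
Let $Q\subset B^3$ be the slightly shrunken exterior of $t$. Then
$\partial Q\cong\partial H$, and we make $Q$ a cavity with the vector $v$, inside
the coupon $B^3$. The exterior of this $\T$-graph is $\partial H\times I$ with a
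vector $c^i_0$ inserted along each $\gamma$. Its value is a non-zero multiple of $v$.

Consequently, the morphisms of $\U_\T$ between cobordant surfaces are all even
linear maps commuting with the flips. So $\U_\T$ is semisimple and moderate, and
$Z$ is a super fibre functor on it.

Next we show that $G$ induces a functor $\U_\T\to\U_\R$. Let
$N=\sum\lambda_kN_k$ be a combination of cobordisms $\emptyset\to\Sigma$ with
$\T$-graphs, such that $Z(N)=0$. Let $N':\Sigma\to\emptyset$ contain an
$\R$-colored graph. We must check that $\tau(N'\circ GN)=0$. Using index one
surgeries and evaluating closed components, we may assume that $N'$ and all
$N'\circ N_k$ are connected. By Theorem \ref{cat} we may assume that the edges in
$N'$ are colored by objects $X_i$ and $p$. Collect all coupons of $N'$ in one
ball, where they form a morphism $f:GW\to1$.

Present $N'\circ N_k$ by an even link outside this ball and color that link by
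$\Omega$. The exterior of the ball, with the scalar factor in (\ref{tau}), is
then a morphism $t_k:1\to W$ of $\T$. If we put any decorated tangle $t'$ in place
of $f$, we get $\sum\lambda_k\br{t'\circ t_k}=0$, because $Z(N)=0$. Thus
$\sum\lambda_kt_k=0$ in $\T$, and
$\tau(N'\circ GN)=f\circ G(\sum\lambda_kt_k)=0$.

The super fibre functor of $\U_\R$ now gives a second one on $\U_\T$. By Deligne's
theorem it is isomorphic to $Z$. Restrict this isomorphism to cobordisms without
graphs. \qed

\begin{thm}\label{uniq}
If $Z=Z_{\R',\eta,\kappa}$, then $\R(\T)$ is ribbon equivalent to $\R'$.
\end{thm}

\pf By construction, $Z$ extends to cobordisms with $\R'$-colored graphs. For a
simple $Y\in\R'$ let $c_j^Y$ be the vector of $S_j\times D^2$ with $Y$-colored
core. Put $a=\varepsilon(c_0^Y)=\eta\br Y$. Let $F$ be a pair of pants with one or
two incoming circles, and glue these solid tori to the incoming boundary of
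$F\times S$. The result arises from the outgoing solid tori by an index one
surgery. The cores cross the new sphere twice, in opposite directions. By
(\ref{free}) and the killing property we may undo the surgery and reconnect the
strands, at the cost of a factor $(\eta\br Y)^{-1}$. Thus
$$Z(F\times S)\Bigl(\bigotimes c^Y\Bigr)=a^{-1}\bigotimes c^Y.$$

It follows that $e_Y=ac_0^Y$ is an idempotent. It is primitive, since its
coproduct is a multiple of $e_Y\otimes e_Y$, and $(a,c_0^Y,c_1^Y)$ is one of
the four choices allowed in Lemma \ref{block}. The objects $Y\otimes p$ give all
four. By the surgery rule, the unit of $A$ is the sum of the $e_Y$ over the
$\PP$-orbits. So the colors $i\in\Lambda$ are given by simple objects $Y_i$, one
from each orbit.

Let $\J$ have the words in the colors as objects. We let $\Hom(W,W')$ be the
corresponding morphism space of $\R'$ if $W'\otimes W^*$ is balanced, and zero
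otherwise. This is a semisimple moderate ribbon category. Consider the decorated
tangles whose cavities are filled with $\R'$-colored graphs. They can be
evaluated both in $\J$ and in $\T$.

The evaluation in $\J$ is onto. Indeed, take
$f:1\to W=X\otimes X^*\otimes X'\otimes X'^*\cdots$. Close the coupon $f$ by caps
and place it below the tangle of cups with boundary $W$. Surround each cap and
the cup above it by an $\omega$-colored ring. By (\ref{free}) the value is a
non-zero multiple of $f$, and the closed graph and the rings can be enclosed in
cavities. On the other hand, if a combination $t$ of such tangles vanishes in
$\J$, then $z(t)=0$. By (\ref{pair}) it vanishes in $\T$.

We thus get dominant ribbon functors $\J\to\R'$ and $\J\to\T\to\R(\T)$. The
morphism $\pi_W$ belongs to $\J$, and in both targets it becomes the projection
onto the transparent part. Since the functors are faithful and dominant, it is
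this projection in $\J$ as well. Lemma \ref{univ} gives
$\R'\simeq\R(\J)\simeq\R(\T)$. \qed

The numbers $\eta$ and $\kappa$ are read off from the values of $Z$ on spheres.
Write $\xi(\B)$ for the number $\xi$ of $\tilde\B$. Lemma \ref{bij} and Theorems
\ref{exist}, \ref{iso} and \ref{uniq} now give our main result.

\begin{thm}\label{main}
The map $(\B,\eta,\kappa)\mapsto Z_{\tilde\B,\eta,\kappa}$ is a bijection onto
the set of isomorphism classes of simple spin TQFT's. Here $\B$ runs over the
slightly degenerate braided fusion categories up to braided equivalence,
$\eta^2=2/\dim\B$ and $\kappa^{48}=\xi(\B)$.
\end{thm}

\noindent{\bf Remark.} For the category of super vector spaces we have $\xi=1$,
and the 96 theories are indexed by $\mu_2\times\mu_{48}$. This agrees with the
group of invertible theories found by homotopy theory in \cite{FT}.

\begin{cor}
For each $r$ there are only finitely many simple spin TQFT's with
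$\dim V(S\times S)=r$.
\end{cor}

\pf By the proof of Theorem \ref{uniq}, $\B$ has rank $2r$. There are finitely many
braided fusion categories of a given rank \cite{JMNR}. \qed

\begin{center}{\bf Spin$^d$ and cohomological refinements}\end{center}

Let us equip our cobordisms in addition with principal $\Z_d$-bundles. A spin
structure and such a bundle determine a spin$^d$ structure, and every spin$^d$
structure on a 3-manifold arises in this way. So a TQFT for either of the two
kinds of structure in \cite{Bl,B2} gives a TQFT on this category.

\begin{thm}
Let $Z$ be a simple TQFT on spin cobordisms with $\Z_d$-bundles. Then there are a
$\Z_d$-graded $\PP$-modular category, with $\PP$ in degree zero, and numbers
$\eta,\kappa$ as in Section 2, such that
$$Z(M,h)=d\,\eta\,\kappa^{\sigma(M)-3\sign L}\,
\br{L(\omega_{h_1},\dots,\omega_{h_m})}.$$
Here $L$ is an even link presenting $M$, $h_j$ is the value of
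$h\in H^1(M;\Z_d)$ on its $j$th meridian, and $\omega_k$ is the part of
degree $k$ of $\omega$.
\end{thm}

\pf Summing over the bundles (see \cite{FQ,SW}) yields a spin TQFT $\bar Z$. Its
space for a surface is the sum, over the classes of bundles, of the vectors
fixed by the bundle automorphisms. On closed connected manifolds
$\bar Z(M)=d^{-1}\sum_hZ(M,h)$. This theory is simple, and we apply Sections 3
and 4 to it.

The holonomy along the second factor of $S\times S$ splits $A$ into ideals. So
each $i\in\Lambda$ has a degree in $\Z_d$. Giving $\PP$ the degree zero, we get a
grading of $\T$. The part $\Omega_k$ of $\Omega$ represents the solid torus
$D^2\times S$ with holonomy $k$. Hence
$$\eta\,\br{L(\Omega_{h_1},\dots,\Omega_{h_m})}=d^{-1}Z(S^3(L),h).$$

Let $\zeta$ be a primitive $d$th root of unity. Let $w\in A$ be the vector of
$S\times D^2$ in which the bundle with holonomy $l$ along the core has the extra
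weight $\zeta^l$. A ring carrying $w$ acts by $\zeta^k$ on an object of degree
$k$. But $w$ is a combination of the $c_0^i$, so this ring acts on transparent
objects as it does on $1$. Thus $\E$ has degree zero, and the grading descends
to $\R(\T)$. Finally, $\Omega_k$ and $\omega_k$ agree on even knots, since in
Theorem \ref{cat} we compared $\Omega$ and $\omega$ orbit by orbit. \qed

Note that the last theorem describes the invariants of closed manifolds only.
Note also that the assumption $\dim V(S^2)=1$ is used from the proof of Theorem
\ref{torus} onwards. Theories whose sphere algebra has nilpotent elements are
not treated here.

\end{document}
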